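\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Uc}{\mathcal{U}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\begin{document}

\title[Magnus Embeddings of Galois Groups]{Magnus Embeddings of
Galois Pro-$p$-Groups and the Quadratic Dual of Milnor $K$-Theory}
\author{Claude}
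\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field of characteristic not $p$ containing an
algebraically closed field, and let $T$ be the maximal pro-$p$
quotient of its absolute Galois group. We show that $T$, whatever its
rank, embeds in the unit group of the completed quadratic dual of the
Milnor $K$-theory of $F$ with coefficients in $\Q_p$. The linear term
of the embedding is the Kummer pairing. For function fields over
$\bar\Q$ or $\bar{\mathbb F}_\ell$, this realizes $T$ as a compact
Zariski dense subgroup of a pro-unipotent group defined by the
Steinberg relations alone. The homomorphism is constructed with
Frobenius weights, and its injectivity is proved with Smith theory.
\end{abstract}


\maketitle

\parskip=8pt plus 2pt minus 2pt

Let $p$ be a prime and $F$ a field containing a primitive $p$th root
of unity $\xi_p$. Write $G_F=\Aut(\bar F/F)$, and let $T=G_F(p)$ be
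the Galois group of the maximal $p$-extension $F(p)$ of $F$.

By the Bloch-Kato Conjecture, now a theorem, the cohomology of $T$ is
the Milnor $K$-theory of $F$ modulo $p$. The problem that remains is
to pass from the cohomology to the group. Lemire, Min\'a\v{c} and
Swallow \cite{LMS} extracted from Milnor $K$-theory the module
structure of the cohomology of subgroups of index $p$, with the aim
of understanding Sylow subgroups of absolute Galois groups. For $T$
of finite rank a complete answer is now available, since
Pstr\k{a}gowski \cite{Ps} has proved the elementary type conjecture.
That result does not describe the Galois groups of function fields or
their Sylow subgroups, which have infinite rank.

In arbitrary rank the expected answer is a Koszul duality. The
conjectures of Positselski and Vishik \cite{PV} and of Weigel predict
that the graded algebra of $\Fp[[T]]$ is the quadratic dual of
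$K_*F/p$. (See \cite{MPQT}; one assumes $\sqrt{-1}\in F$ if $p=2$.)
The model is the embedding, due to Magnus \cite{Ma}, of a free group
in an algebra of noncommutative power series. In this paper we prove
that an embedding of this kind exists over $\Q_p$ whenever $F$
contains an algebraically closed field. We do not prove the
conjectures modulo $p$, because our embedding may have denominators.

The construction of the homomorphism adapts a known principle, that
weights force the unipotent completion of a fundamental group to be
graded. It is due to Morgan \cite{Mo} and Deligne \cite{D1}; see also
Kohno \cite{Ko} and Pridham \cite{Pr}. This principle says nothing
about injectivity. Indeed the pro-$p$ fundamental group of a variety
can have torsion, and then it embeds in no unipotent group over
$\Q_p$.

We obtain injectivity from the Galois action on pro-$p$ paths in
lines punctured at rational points. For $\PP^1_{\Q}\setminus
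\{0,1,\infty\}$ the kernel of this action was studied by Anderson and
Ihara \cite{AI}, and it was identified for odd regular $p$ by the
work of Sharifi \cite{Sh} and Brown \cite{Br}. For profinite paths,
Bely\u{\i} \cite{Be} showed how to move algebraic punctures to
rational ones, but his covers are not $p$-covers. Our substitute is
to realize a hyperplane arrangement over $F(\root{p}\of{a})$ as the
fixed locus of a group of order $p$ acting on a subspace arrangement
over $F$.

\section{Main Theorems}

Except in Theorem~\ref{th:paths} and sections~\ref{se:lemmas} and
\ref{se:paths}, we assume that $F$ contains an algebraic closure $k$
of its prime field. Set
\begin{equation*}
    V=(F^\times/k^\times)\otimes\Q_p,
\end{equation*}
and let $R\subset V\otimes V$ be spanned by the tensors
$a\otimes(1-a)$, $a\ne 0,1$. The quadratic algebra with generators
$V$ and relations $R$ is the Milnor ring $K_*F\otimes\Q_p$ modulo the
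ideal generated by $k^\times$. Since symbols are antisymmetric, $R$
contains all symmetric tensors. Put $C_0=\Q_p$, $C_1=V$, and
\begin{equation*}
    C_n=\bigcap_{i+j=n-2}V^{\otimes i}\otimes R\otimes V^{\otimes j}
    \qquad (n\ge 2).
\end{equation*}
Then $C=\bigoplus C_n$ is a commutative Hopf algebra under the
shuffle product and deconcatenation. Its dual algebra
\begin{equation*}
    M_F=\prod_{n\ge 0}C_n^*
\end{equation*}
is the completed quadratic dual of Milnor $K$-theory. We give it the
topology of pointwise convergence on $C$. The scheme $\Uc_F=\Spec C$
is a pro-unipotent group over $\Q_p$, and $\Uc_F(\Q_p)$ is the group
of group-like elements of $M_F$.

Fix a compatible system of $p$-power roots of unity. For $f\in
F^\times$ we denote by $(f)\colon T\to\Z_p$ the Kummer character of
$f$.

\begin{theorem}\label{th:main}
    Let $F$ be a field of characteristic not $p$ containing an
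    algebraically closed field. There is a continuous homomorphism
    \begin{equation*}
        \rho=1+\rho_1+\rho_2+\cdots\colon T\to M_F^\times
    \end{equation*}
    such that
    \begin{enumerate}
        \item\label{it:lin} $\rho_1(g)\in V^*$ is the functional
        $f\mapsto (f)(g)$
        \item\label{it:inj} $\rho$ is injective
        \item\label{it:gp} $\rho(T)\subset\Uc_F(\Q_p)$.
    \end{enumerate}
    If $F$ is finitely generated over $k$, then moreover
    \begin{enumerate}
        \setcounter{enumi}{3}
        \item\label{it:dense} $\rho(T)$ is Zariski dense in $\Uc_F$.
    \end{enumerate}
\end{theorem}

\begin{remark*}
    If $F=k(t)$, then $R=V\otimes V$ and $\rho$ is a Magnus expansion
    of the free pro-$p$-group $T$. The theorem also applies to the
    fixed field of any closed pro-$p$-subgroup of $G_F$, and hence to
    the Sylow $p$-subgroups of $G_F$.
\end{remark*}

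The following two corollaries keep the hypotheses of
Theorem~\ref{th:main}. We write $U_n(\Z_p)$ for the group of upper
unitriangular matrices of size $n$.

\begin{corollary}\label{co:res}
    Every finite Galois $p$-extension of $F$ lies in a Galois
    extension whose group is a closed subgroup of some $U_n(\Z_p)$.
    The ring $\Fp[[T]]$ has no zero divisors.
\end{corollary}

\begin{corollary}\label{co:massey}
    Let $a_1,\dots,a_n\in F^\times$, and suppose that each
    $\{a_i,a_{i+1}\}$ is torsion in $K_2F$. Then for some $r\ge 0$
    there is a continuous homomorphism $T\to U_{n+1}(\Z_p)$ with
    superdiagonal $p^r(a_1),\dots,p^r(a_n)$.
\end{corollary}

Part (\ref{it:inj}) depends on a statement about paths. A
\emph{$p$-cover} is a finite \'etale cover whose monodromy group is a
$p$-group, and a \emph{pro-$p$ path} is an isomorphism between two
fibre functors on $p$-covers. For a finite set $S\subset F$ and
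$x,y\in F\setminus S$, let $P(S;x,y)$ be the set of pro-$p$ paths
from $x$ to $y$ on $\A^1_{\bar F}\setminus S$. It is a torsor under a
free pro-$p$-group with abelianization $\Z_p(1)^S$. Let $N_F$ be the
subgroup of $G_F$ acting trivially on all of the sets $P(S;x,y)$.

\begin{theorem}\label{th:paths}
    If $F$ is an infinite field containing $\xi_p$, then
    $N_F=G_{F(p)}$.
\end{theorem}

\section{Weights, Paths, and Configuration Spaces}\label{se:quoted}

Besides the standard properties of \'etale cohomology we use three
known results.

The first concerns weights. If $k$ has characteristic $\ell>0$, let
$\varphi$ be the Frobenius automorphism of $k$. If $k=\bar\Q$, fix a
prime $\ell\ne p$ and let $\varphi$ be an arithmetic Frobenius
element in a decomposition group at $\ell$. In both cases $\varphi$
raises $p$-power roots of unity to the $\ell$th power.

\begin{theorem}[\cite{D1}, \cite{dJ}, \cite{RZ}]\label{th:weights}
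    Let $k_1\subset k$ be finite over the prime field and fixed by
    $\varphi^m$, $m\ge 1$, and let $X$ be a smooth $k_1$-variety. The
    eigenvalues of $\varphi^{-m}$ on $H^i(X_k,\Q_p)$ are algebraic
    numbers whose complex absolute values are at most $\ell^{mi}$.
\end{theorem}

\noindent Good reduction is not required. We recall how the
references combine. By alterations one may assume that $X$ is the
complement of a strict normal crossings divisor in a smooth
projective variety. Then $H^i(X_k)$ is built from subquotients of
groups $H^{i-j}(Y_k)(-j)$ with $Y$ smooth and projective. The weights
of $H^{i-j}(Y_k)$ are at most $2(i-j)$, by \cite{D1} in positive
characteristic and by \cite{dJ} and \cite{RZ} in characteristic zero.

The second is Beilinson's description of paths. We write $I$ for the
augmentation ideal of the completed group algebra of the fundamental
group.

\begin{theorem}[{\cite[Prop.~3.4]{DG}}]\label{th:beilinson}
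    Let $L$ be a field of characteristic not $p$, $S\subset L$ a
    finite set, $U=\A^1_L\setminus S$, and $x\ne y$ points of $U(L)$.
    For $n\ge 1$ let $Z\subset U^n$ be the union of the hyperplanes
    \begin{equation*}
        x=t_1,\quad t_1=t_2,\quad\dots,\quad t_{n-1}=t_n,\quad t_n=y.
    \end{equation*}
    Then $H^n(U^n_{\bar L},Z_{\bar L};\Fp)$ is $G_L$-equivariantly
    dual to $\Fp[[P(S;x,y)]]/I^{n+1}$.
\end{theorem}

\noindent The reference treats topological spaces, naturally in
$(U,x,y)$. To obtain the \'etale form, apply it to the classifying
spaces of the finite quotients of the groupoid $\Pi$ of pro-$p$ paths
on $\{x,y\}$, and pass to the limit. The relative cohomology is
computed by the cubical diagram of the intersections of the
hyperplanes, whose nonempty terms are powers of $U$. The canonical
$G_L$-equivariant map from $U_{\bar L}$ to the classifying topos of
$\Pi$ is an isomorphism on $\Fp$-cohomology. By the K\"unneth formula
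it is therefore one on each term of the diagram.

The third concerns the space $\Conf_r$ of $r$-tuples
$(t_1,\dots,t_r)$ of distinct points of $\A^1_k$.

\begin{theorem}\label{th:conf}\
    \begin{enumerate}
        \item\label{it:arnold} \textup{(\cite{Ar}, \cite{Le})} The
        Kummer classes $e_{ij}=e_{ji}$ of the functions $t_i-t_j$,
        $i<j$, form a basis of $H^1(\Conf_r,\Q_p)$. The kernel of the
        cup product $H^1\otimes H^1\to H^2$ is spanned by the
        symmetric tensors and the tensors
        \begin{equation*}
            e_{hi}\otimes e_{ij}+e_{ij}\otimes e_{jh}
            +e_{jh}\otimes e_{hi}.
        \end{equation*}
        \item\label{it:lisse} \textup{(\cite[Exp.~XIII]{SGA1})} The
        path torsors $P(\{t_1,\dots,t_{r-2}\};t_{r-1},t_r)$ are the
        geometric stalks of an inverse system of finite locally
        constant sheaves on $\Conf_r$.
    \end{enumerate}
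\end{theorem}

\section{Notation and Lemmas}\label{se:lemmas}

In this section and the next, $F$ is any infinite field containing
$\xi_p$. Covers, sheaves and cohomology of an $F$-variety always
refer to its base change to $\bar F$, and the default coefficients
are $\Fp$. A locally constant sheaf of finite $\Fp$-spaces is
\emph{unipotent} if its monodromy group is a $p$-group.

A \emph{linear variety} is the complement, in a projective space over
$F$, of finitely many linear subspaces defined over $F$. It may be
empty. An open subset of this form is a \emph{linear open subset}. An
$F$-morphism is \emph{linear} if linear open subsets pull back to
linear open subsets. Maps induced by injective $F$-linear maps are
linear, and so is the map to a point.

A \emph{cell} is a linear variety of the form $\A^n\setminus
\{f_1\cdots f_m=0\}$, where the $f_i$ are nonconstant, pairwise
nonproportional affine functions over $F$. We define \emph{fibred
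cells} inductively. A point is a fibred cell. If $B\subset\A^{n-1}$
is a fibred cell and $a_0,\dots,a_m$ are affine functions over $F$
whose differences vanish nowhere on $B$, then
\begin{equation}\label{eq:fibred}
    U=\{(b,t)\in B\times\A^1 : t\ne a_1(b),\dots,a_m(b)\}
\end{equation}
is a fibred cell, in any affine coordinates. The extra function $a_0$
gives a section of $U\to B$. This is a variant of the fiber-type
arrangements of Falk and Randell \cite{FR}.

\begin{lemma}\label{le:cells}\
    \begin{enumerate}[(a)]
        \item\label{it:line} Let $y$ be an $\bar F$-point of a cell
        $\A^n\setminus\{f_1\cdots f_m=0\}$, $n\ge 1$. For some
        nonzero $v\in F^n$ the line $y+\bar Fv$ meets the hyperplanes
        $f_i=0$ in $m$ distinct points.
        \item\label{it:nbhd} Every $\bar F$-point $y$ of a linear
        variety has an open neighborhood which is a fibred cell.
    \end{enumerate}
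\end{lemma}

\begin{proof}
    The linear forms $df_i$ are nonzero. So are the forms
    $f_i(y)\,df_j-f_j(y)\,df_i$, $i\ne j$, since otherwise
    $f_i/f_i(y)=f_j/f_j(y)$. As $F$ is infinite, some nonzero $v\in
    F^n$ is killed by none of these forms. This proves
    \eqref{it:line}.

    For \eqref{it:nbhd} we use induction on the dimension $n$, the
    case $n=0$ being clear. Each removed subspace is an intersection
    of $F$-hyperplanes, one of which misses $y$. Hence $y$ has a
    neighborhood which is a cell $\A^n\setminus\{f_1\cdots f_m=0\}$.
    Choose one more hyperplane $f_0=0$ missing $y$, apply
    \eqref{it:line} to $f_0,\dots,f_m$, and take coordinates $(b,t)$
    in which $v$ is the direction of the $t$-axis. The hyperplanes
    become graphs $t=a_i(b)$, and the $a_i$ take distinct values at
    $b(y)$. By induction $b(y)$ lies in a fibred cell $B$ on which
    their differences do not vanish, and \eqref{eq:fibred} is the
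    required neighborhood.
\end{proof}

The next lemma is the $K(\pi,1)$ property of fibred cells. We give a
proof valid in all characteristics, following the effacement method
of Nori \cite{No}.

\begin{lemma}\label{le:kpi}
    Let $U$ be a fibred cell, $Y\to U$ a $p$-cover, and $j>0$. Every
    class in $H^j(Y)$ vanishes on some $p$-cover of $U$ which maps
    onto $Y$.
\end{lemma}

\begin{proof}
    We claim that every unipotent sheaf $\Lc$ on $U$ embeds in a
    unipotent sheaf $\Lc'$ such that $H^j(U,\Lc)\to H^j(U,\Lc')$ is
    zero for all $j>0$. Granting this, $H^*(U,-)$ is an effaceable
    $\delta$-functor on unipotent sheaves, so it is the cohomology of
    the pro-$p$ fundamental group of $U$. Then the cohomology of a
    component of $Y$ is that of an open subgroup, and the lemma
    follows.

    We prove the claim by induction on the dimension. Let $\pi\colon
    U\to B$ be the projection in \eqref{eq:fibred} and $s$ its
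    section. By the Gysin sequence, $R^i\pi_*\Fp$ is constant for
    $i=0,1$ and zero for $i>1$. Hence $R^i\pi_*\Lc$ is unipotent for
    $i=0,1$ and zero for $i>1$. Put
    \begin{equation*}
        \Lc_0=\ker(\Lc\to s_*s^*\Lc),\qquad \Mc=R^1\pi_*\Lc_0.
    \end{equation*}
    The fibres of $\pi$ are connected, so $\pi_*\Lc_0=0$. The sheaf
    $\Mc$ is unipotent and maps onto $R^1\pi_*\Lc$. The Leray
    spectral sequence gives
    \begin{equation*}
        H^1(U,\Lc_0\otimes\pi^*\Mc^\vee)=\End(\Mc).
    \end{equation*}
    The image of the identity in $H^1(U,\Lc\otimes\pi^*\Mc^\vee)$
    defines an extension
    \begin{equation*}
        0\to\Lc\to\Lc_1\to\pi^*\Mc\to 0
    \end{equation*}
    whose connecting map $\Mc\to R^1\pi_*\Lc$ is surjective. Thus
    $R^1\pi_*\Lc\to R^1\pi_*\Lc_1$ is zero, and the image of
    $H^j(U,\Lc)$ in $H^j(U,\Lc_1)$ comes from $H^j(B,\pi_*\Lc_1)$. By
    induction there is an embedding $\pi_*\Lc_1\to\Nc$ of unipotent
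    sheaves killing these groups for $j>0$. Take for $\Lc'$ the
    pushout of $\Lc_1$ and $\pi^*\Nc$ along $\pi^*\pi_*\Lc_1$.
\end{proof}

For $g\in G_F$ and an $F$-variety $X$, we write $g_X$ for the induced
automorphism of the scheme $X_{\bar F}$.

\begin{lemma}\label{le:lift}
    Let $g\in N_F$, let $X$ be a linear variety, and let $Y\to X$ be
    a $p$-cover. There is a unique automorphism $g_Y$ of $Y$ over
    $g_X$ which fixes every point above $X(F)$. These automorphisms
    commute with all morphisms of $p$-covers lying over $F$-morphisms
    of linear varieties.
\end{lemma}

\begin{proof}
    We may assume that $\dim X>0$. We first show that $g$ fixes every
    pro-$p$ path between two points $x,y\in X(F)$. Choose a cell
    $U=\A^n\setminus\{f_1\cdots f_m=0\}$ in $X$ containing $x$ and
    $y$. Every path in $X$ comes from $U$. The classes of the $f_i$
    form a basis of $H^1(U)$. By
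    Lemma~\ref{le:cells}\eqref{it:line}, they remain independent on
    $D\cap U$ for some $F$-line $D$ through $x$. By the Frattini
    argument, the pro-$p$ fundamental group of $D\cap U$ at $x$ maps
    onto that of $U$. Since $D\cap U$ is an affine line with rational
    punctures, $g$ acts trivially on both groups. A line through $x$
    and $y$ supplies one path fixed by $g$, and so all paths are
    fixed.

    Since $g$ acts trivially on the fundamental group at $x$, there
    is a lift $g_Y$ fixing the fibre over $x$. Since $g$ fixes the
    paths from $x$ to $y$, this lift also fixes the fibre over $y$.
    Two lifts of one morphism to an \'etale cover coincide if they
    agree at a geometric point of each component of the source. The
    fibre over $x$ meets every component of $Y$, which gives both the
    uniqueness and the last assertion.
\end{proof}

By a \emph{linear diagram} we mean a functor $X_\bullet$ from a
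finite category to linear varieties and linear morphisms. Its
cohomology $H^*(X_\bullet)$ is that of the total \'etale topos
\cite[Exp.~VI, \S7]{SGA4}, or equivalently that of the homotopy limit
of the complexes $R\Gamma(X_i,\Fp)$. When the category is a finite
group, this is equivariant cohomology.

\begin{proposition}\label{pr:diagram}
    The group $N_F$ acts trivially on the cohomology of every linear
    diagram.
\end{proposition}

\begin{proof}
    For a linear variety $X$ we define a site $\Sc(X)$. Its objects
    are pairs $(U,Y)$, with $U$ a linear open subset of $X$ and $Y\to
    U$ a $p$-cover. A morphism $(U,Y)\to(U',Y')$ is an inclusion
    $U\subset U'$ together with a morphism $Y\to Y'$ over it. The
    coverings are the families which are jointly surjective on $Y'$.
    The functor $u\colon(U,Y)\mapsto Y$ preserves finite limits and
    coverings. It therefore defines a morphism $\varepsilon$ from the
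    \'etale topos of $X_{\bar F}$ to the topos of $\Sc(X)$.

    The components of $Y$ form a covering of $(U,Y)$, so
    $\varepsilon_*\Fp=\Fp$. For $j>0$ the sheaf $R^j\varepsilon_*\Fp$
    is associated with $(U,Y)\mapsto H^j(Y)$, and it vanishes by
    Lemmas~\ref{le:cells}\eqref{it:nbhd} and \ref{le:kpi}. Hence
    $\varepsilon^*\colon H^*(\Sc(X),\Fp)\to H^*(X)$ is an
    isomorphism.

    Pullback makes $\Sc(X)$ and $\varepsilon$ functorial for linear
    morphisms. A linear diagram thus gives a morphism of total topoi,
    again denoted $\varepsilon$. The map
    \begin{equation*}
        \varepsilon^*\colon H^*(\Sc(X_\bullet),\Fp)\to H^*(X_\bullet)
    \end{equation*}
    is an isomorphism, because it is one at each vertex.

    Now let $g\in N_F$. The automorphisms $g_Y$ of
    Lemma~\ref{le:lift} give isomorphisms $Y\to g_X^*Y$. By the same
    lemma these form an isomorphism of functors $u\simeq g_X^*\circ
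    u$, compatible with all arrows of the diagram. Therefore
    $\varepsilon\circ g$ and $\varepsilon$ are isomorphic morphisms
    of total topoi, and $g^*\varepsilon^*=\varepsilon^*$ on
    cohomology. Since $\varepsilon^*$ is surjective, $g^*$ is the
    identity.
\end{proof}

\section{Proof of Theorem~\ref{th:paths}}\label{se:paths}

\begin{proposition}\label{pr:smith}
    Let $L=F(r)$, where $r^p=a\in F^\times\setminus F^{\times p}$.
    Then $N_F\subset N_L$.
\end{proposition}

\begin{proof}
    Let $g\in N_F$. Since $g$ fixes the paths from $1$ to $a$ on
    $\A^1\setminus\{0\}$, it fixes $r$. Hence $g\in G_L$.

    Take $S$, $x\ne y$, $U$, $n$ and $Z$ over $L$ as in
    Theorem~\ref{th:beilinson}, and put $W=L^{n+1}$. Then $U^n$ is
    the complement in $\PP_L(W)$ of hyperplanes $\PP_L(H_i)$, and $Z$
    is cut out by hyperplanes $\PP_L(W_0),\dots,\PP_L(W_n)$. We now
    regard $W$, the $H_i$ and the $W_j$ as vector spaces over $F$,
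    and we set
    \begin{equation*}
        X=\PP_F(W)\setminus\bigcup_i\PP_F(H_i),\qquad
        Z'=X\cap\bigcup_j\PP_F(W_j).
    \end{equation*}
    Multiplication by $r$ is $F$-linear and preserves these
    subspaces, and its $p$th power is a scalar in $F$. It defines an
    action of $\Gamma=\Z/p\Z$ on the pair $(X,Z')$ by linear
    $F$-automorphisms.

    We first show that $g$ acts trivially on $H^*_\Gamma(X,Z')$. For
    $J\subset\{0,\dots,n\}$ put $X_J=X\cap\bigcap_{j\in
    J}\PP_F(W_j)$. Consider the linear diagram formed by the $X_J$
    with their inclusions, by a point receiving a map from each $X_J$
    with $J\ne\emptyset$, and by the action of $\Gamma$ on all of
    these. By the Mayer-Vietoris property for closed covers, its
    cohomology is that of the homotopy fibre product of
    $R\Gamma_\Gamma(X)$ and $R\Gamma_\Gamma(\mathrm{pt})$ over
    $R\Gamma_\Gamma(Z')$. This is $H^*_\Gamma(X,Z')\oplus
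    H^*(\Gamma,\Fp)$, and Proposition~\ref{pr:diagram} applies.

    Next we use the localization argument of Smith theory (compare
    \cite{Q}). The restriction to the fixed locus,
    \begin{equation}\label{eq:local}
        H^d_\Gamma(X,Z')\to H^d_\Gamma(X^\Gamma,Z'^\Gamma)
        =\bigoplus_{i}H^{d-i}(\Gamma,\Fp)\otimes
        H^i(X^\Gamma,Z'^\Gamma),
    \end{equation}
    is an isomorphism for large $d$. Indeed, the third term of the
    long exact sequence is $H^*_\Gamma(X,\iota_!\Fp)$, where $\iota$
    is the inclusion of the complement of $Z'\cup X^\Gamma$. The
    direct image of $\iota_!\Fp$ on $X/\Gamma$ has stalks which are
    free $\Fp[\Gamma]$-modules. So this term is the cohomology of
    $X/\Gamma$ with coefficients in the sheaf of invariants, and it
    vanishes above degree $2\dim X$. The map \eqref{eq:local} is
    $G_F$-equivariant, and $H^j(\Gamma,\Fp)\ne 0$ for all $j\ge 0$.
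    Hence $g$ acts trivially on $H^*(X^\Gamma,Z'^\Gamma)$.

    It remains to identify the fixed locus. We have
    \begin{equation*}
        W\otimes_F\bar F=\bigoplus_{\sigma\colon L\to\bar F}
        W\otimes_{L,\sigma}\bar F,
    \end{equation*}
    and every $L$-subspace of $W$ decomposes in the same way. The
    element $r$ acts on the summands by the distinct scalars
    $\sigma(r)$. Therefore $(X^\Gamma,Z'^\Gamma)_{\bar F}$ is the
    disjoint union of the $p$ conjugates of $(U^n,Z)_{\bar F}$, and
    $G_L$ acts in the natural way on the component belonging to the
    inclusion $L\subset\bar F$.

    Thus $g$ acts trivially on $H^n(U^n,Z)$. By
    Theorem~\ref{th:beilinson} it acts trivially on
    $\Fp[[P(S;x,y)]]/I^{n+1}$ for all $n$, and hence on $P(S;x,y)$.
    Since a loop at $x$ is a quotient of two paths from $x$ to $y$,
    it also acts trivially on $P(S;x,x)$. So $g\in N_L$.
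\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:paths}]
    A finite Galois $p$-extension $E/F$ is a tower of extensions of
    the kind considered in Proposition~\ref{pr:smith}. Hence
    $N_F\subset N_E\subset G_E$, and so $N_F\subset G_{F(p)}$.

    Conversely, $G_F$ acts trivially on the Frattini quotient
    $\mu_p^S$ of the pro-$p$ fundamental group of $\A^1\setminus S$.
    It therefore acts on this group, and on its torsor $P(S;x,y)$,
    through a pro-$p$-group. Hence $G_{F(p)}\subset N_F$.
\end{proof}

\section{From Steinberg Relations to Representations}\label{se:flat}

We return to the assumption that $k\subset F$. A \emph{test algebra}
is a finite-dimensional graded $\Q_p$-algebra $B=B_0\oplus\dots\oplus
B_N$ with $B_0=\Q_p$. We write $B_+$ for its ideal of positive
degree. For $\lambda\in\Q_p^\times$, let $\delta_\lambda$ be the
automorphism of $B$ which multiplies $B_n$ by $\lambda^n$. An element
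$\omega=\sum f_i\otimes b_i$ of $V\otimes B_1$, with $f_i\in
F^\times$, is \emph{flat} if
\begin{equation}\label{eq:flat}
    \sum_{i,j}f_i\otimes f_j\otimes b_ib_j
    =\sum_\nu z_\nu\otimes(1-z_\nu)\otimes c_\nu
\end{equation}
for some $z_\nu\in F\setminus\{0,1\}$ and $c_\nu\in B_2$. This says
that the map $B_1^*\to V$ given by $\omega$ extends to a graded
coalgebra map $B^*\to C$. So flat elements correspond to continuous
graded homomorphisms $M_F\to B$. Since $C$ is the union of its
finite-dimensional graded subcoalgebras, $M_F$ is the inverse limit
of its quotients which are test algebras.

Choose a transcendence basis of $F/k$, and fix once and for all an
automorphism $\Phi$ of $\bar F$ which extends $\varphi$ and fixes this
basis. It need not preserve $F$. However, $\bar F$ is algebraic over
the fixed field of $\Phi$, so every element of $\bar F$ is fixed by
some power of $\Phi$.

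Let $\omega$ be flat. A pair $(A,m)$ is \emph{adapted} to $\omega$ if
\begin{enumerate}
    \item $A$ is a smooth finitely generated $k$-subalgebra of $F$ in
    which the $f_i$, $z_\nu$ and $1-z_\nu$ of some presentation
    \eqref{eq:flat} are units, and
    \item $\Phi^m$ fixes the $f_i$, a finite set of generators of
    $A$, and the coefficients of a finite set of defining relations
    among them.
\end{enumerate}
Adapted pairs exist, since $F$ is the directed union of its smooth
finitely generated $k$-subalgebras. They form a directed set under
inclusion and divisibility.

Let $\pi_A$ be the Galois group of the maximal extension of the
fraction field of $A$ in $\bar F$ which is unramified over $A$. Since
$\Phi^m$ preserves $A$, it induces an automorphism
$\gamma(g)=\Phi^mg\Phi^{-m}$ of $\pi_A$. Put $q=\ell^m$. For $i\le 2$
the continuous cohomology group $H^i(\pi_A,\Q_p)$ embeds in
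$H^i(\Spec A,\Q_p)$, and $\gamma^*$ corresponds to $\varphi^{-m}$. By
Theorem~\ref{th:weights},
\begin{equation}\label{eq:eigen}
    q^N\text{ is not an eigenvalue of }\gamma^*\text{ on }
    H^i(\pi_A,\Q_p)\text{ if }i\le 2\text{ and }N>i.
\end{equation}
The homomorphism $\kappa=\sum(f_i)\,b_i\colon\pi_A\to B_1$ depends
only on $\omega$, and it satisfies $\kappa\circ\gamma=q\kappa$.

\begin{proposition}\label{pr:integrate}
    Let $(A,m)$ be adapted to a flat element $\omega\in V\otimes
    B_1$. There is a unique continuous homomorphism
    $\rho_\omega\colon\pi_A\to 1+B_+$ with linear term $\kappa$ such
    that
    \begin{equation}\label{eq:homog}
        \rho_\omega\circ\gamma=\delta_q\circ\rho_\omega.
    \end{equation}
\end{proposition}

\begin{proof}
    We use induction on the top degree $N$ of $B$. If $N\le 1$, then
    $\rho_\omega=1+\kappa$. Let $N\ge 2$, and let $\rho'$ be the
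    homomorphism already obtained for $B/B_N$. The central extension
    \begin{equation*}
        0\to B_N\to 1+B_+\to 1+(B/B_N)_+\to 1
    \end{equation*}
    has a continuous set-theoretic section. The obstruction to
    lifting $\rho'$ is therefore a class $o\in H^2(\pi_A,\Q_p)\otimes
    B_N$.

    Suppose that $N=2$. Then $o=\pm\sum(f_i)\cup(f_j)\otimes b_ib_j$.
    The space $(A^\times/k^\times)\otimes\Q_p$ embeds in $V$, so
    \eqref{eq:flat} already holds with this space in place of $V$.
    Elements of $k^\times$ have trivial Kummer class. Each class
    $(z_\nu)\cup(1-z_\nu)$ vanishes on $\Spec A$, because it is
    pulled back from the affine curve $\A^1_k\setminus\{0,1\}$. Hence
    $o=0$.

    Suppose that $N\ge 3$. Equation \eqref{eq:homog} for $\rho'$
    gives $\gamma^*o=q^No$, and again $o=0$, by \eqref{eq:eigen}.

    In either case the lifts of $\rho'$ form a nonempty affine space
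    under the finite-dimensional space $H^1(\pi_A,\Q_p)\otimes B_N$.
    The map $\psi\mapsto\delta_q^{-1}\circ\psi\circ\gamma$ is an
    affine transformation of this space, with linear part
    $q^{-N}\gamma^*$. By \eqref{eq:eigen} the linear part does not
    have the eigenvalue $1$. So there is exactly one fixed point.
\end{proof}

By uniqueness, the homomorphisms $\rho_\omega$ are compatible as
$(A,m)$ grows. Composing with $G_F\to\pi_A$ therefore gives a
homomorphism $G_F\to 1+B_+$ which is independent of the adapted pair.
Its image is a compact subgroup of a unipotent group over $\Q_p$,
hence a pro-$p$-group. We obtain
\begin{equation*}
    \rho_\omega\colon T\to 1+B_+.
\end{equation*}
Uniqueness also shows that for every graded homomorphism $h\colon
B\to B'$ of test algebras,
\begin{equation}\label{eq:natural}
    \rho_{h(\omega)}=h\circ\rho_\omega.
\end{equation}

\section{Proofs of Theorem~\ref{th:main} and Corollaries~\ref{co:res}
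and \ref{co:massey}}

\begin{proof}[Proof of Theorem~\ref{th:main}]
    By \eqref{eq:natural}, the homomorphisms attached to the test
    quotients of $M_F$ define a continuous homomorphism $\rho\colon
    T\to M_F^\times$, and every $\rho_\omega$ factors through it.
    Item (\ref{it:lin}) holds by construction.

    We prove (\ref{it:inj}). Let $g\in G_F$ map into the kernel of
    $\rho$. By Theorem~\ref{th:paths} it suffices to show that $g$
    acts trivially on each $P=P(S;x,y)$ with $x\ne y$. List the
    elements of $S$, followed by $x$ and $y$, as a point
    $a=(a_1,\dots,a_r)$ of $\Conf_r(F)$. The modules
    $\Z_p[[P]]/I^{n+1}$ are free over $\Z_p$, and their inverse limit
    is $\Z_p[[P]]$. So it suffices to show, for each $n$, that $g$
    acts trivially on
    \begin{equation*}
        E=(\Z_p[[P]]/I^{n+1})\otimes\Q_p.
    \end{equation*}
    We do this by showing that the action of $G_F$ on $E$ is one of
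    the $\rho_\omega$.

    Every automorphism of $\bar F$ fixing $a$ acts on $E$ and
    preserves the $I$-adic filtration, whose $i$th graded piece is a
    sum of copies of $\Q_p(i)$. Choose $m$ such that $\Phi^m$ fixes
    $a$. Then $\Phi^m$ acts on the $i$th piece by $q^i$, where
    $q=\ell^m$. These scalars are distinct, so the eigenspaces of
    $\Phi^m$ give a splitting $E=\bigoplus E_i$ of the filtration. It
    does not change if $m$ is replaced by a multiple. Define a test
    algebra $B\subset\End(E)$ by
    \begin{equation*}
        B_0=\Q_p,\qquad B_j=\bigoplus_i\Hom(E_i,E_{i+j})\quad(j>0).
    \end{equation*}
    Conjugation by $\Phi^m$ acts on $B$ as $\delta_q$.

    By Theorem~\ref{th:conf}(\ref{it:lisse}), $G_F$ acts on $E$
    through the fundamental group $\pi_1(\Conf_r,a)$. This group acts
    trivially on the graded pieces, because the punctures are labeled
    and $k$ contains the roots of unity. Its action is thus a
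    homomorphism
    \begin{equation*}
        \theta=1+\theta_1+\theta_2+\cdots\colon
        \pi_1(\Conf_r,a)\to 1+B_+.
    \end{equation*}
    Here $\theta_1$ is a homomorphism, so
    $\theta_1=\sum_{i<j}e_{ij}\,b_{ij}$ with $b_{ij}\in B_1$, by
    Theorem~\ref{th:conf}(\ref{it:arnold}). Put
    \begin{equation*}
        \omega=\sum_{i<j}(a_i-a_j)\otimes b_{ij}\in V\otimes B_1.
    \end{equation*}

    We claim that $\omega$ is flat. The cocycle
    $\theta_1\cup\theta_1$ is the coboundary of $-\theta_2$. Hence
    the tensor $\sum e_{ij}\otimes e_{i'j'}\otimes b_{ij}b_{i'j'}$ is
    killed by the cup product on $\Conf_r$. It is enough to see that
    the substitution $e_{ij}\mapsto a_i-a_j$ takes the kernel of this
    cup product into $R$. This is clear for symmetric tensors. The
    three-term tensor of Theorem~\ref{th:conf}(\ref{it:arnold})
    becomes, modulo symmetric tensors, the Steinberg tensor
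    \begin{equation*}
        \frac{a_h-a_i}{a_h-a_j}\otimes\frac{a_i-a_j}{a_h-a_j}.
    \end{equation*}
    The claim follows.

    Replacing $m$ by a multiple, choose a pair $(A,m)$ adapted to
    $\omega$ with $a\in\Conf_r(A)$, and pull $\theta$ back to
    $\pi_A$. Its linear term is $\kappa$. Each element of $\pi_A$
    lifts to an automorphism $\sigma$ of $\bar F$ fixing $A$, and the
    action of $\Phi^m\sigma\Phi^{-m}$ on $E$ is the conjugate by
    $\Phi^m$ of the action of $\sigma$. Hence
    $\theta\circ\gamma=\delta_q\circ\theta$. By the uniqueness in
    Proposition~\ref{pr:integrate}, $\theta=\rho_\omega$ on $\pi_A$.
    Therefore $\theta(g)=1$, and (\ref{it:inj}) is proved.

    For (\ref{it:gp}), let $M_F\to B$ correspond to $\omega$. The
    composite of the comultiplication of $M_F$ with the map to
    $B\otimes B$ corresponds to the flat element $\omega\otimes
    1+1\otimes\omega$. The homomorphism
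    $\rho_\omega\otimes\rho_\omega$ has the linear term belonging to
    this element, and it satisfies \eqref{eq:homog}. By uniqueness it
    equals $\rho_{\omega\otimes 1+1\otimes\omega}$. As $B$ varies,
    this says that each $\rho(g)$ is group-like.

    Finally we prove (\ref{it:dense}). A subgroup of a pro-unipotent
    group is Zariski dense if no nonzero additive character vanishes
    on it. The additive characters of $\Uc_F$ are the primitive
    elements of $C$, that is, the elements of $V$. By (\ref{it:lin})
    they restrict to $T$ through the Kummer map $V\to\Hom(T,\Q_p)$.
    If $F/k$ is finitely generated, then $F^\times/k^\times$ is a
    free abelian group, and this map is injective by Kummer theory.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:res}]
    Since $T$ is compact and $\rho$ is injective, $T$ is the inverse
    limit of its images $T_B$ in the groups $1+B_+$, where $B$ runs
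    over the test quotients of $M_F$. Every finite quotient of $T$
    factors through some $T_B$. The compact group $T_B$ acts
    faithfully and unipotently on $B$ by left multiplication, and it
    stabilizes a lattice. Hence it is a closed subgroup of some
    $U_n(\Z_p)$.

    In particular $T_B$ is a torsion-free $p$-adic analytic
    pro-$p$-group, so $\Fp[[T_B]]$ has no zero divisors \cite{AB}.
    Neither does the inverse limit $\Fp[[T]]$ of these rings.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:massey}]
    Let $B$ be spanned by the identity and the matrix units
    $E_{ij}$, $1\le i<j\le n+1$, with $E_{ij}$ in degree $j-i$. The
    hypothesis implies that $\omega=\sum a_i\otimes E_{i,i+1}$ is
    flat. The image of $\rho_\omega$ is compact, so
    $\delta_{p^r}\circ\rho_\omega$ has integral entries for large
    $r$. Its superdiagonal is $p^r(a_1),\dots,p^r(a_n)$.
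\end{proof}

\begin{thebibliography}{MPQT}

\bibitem[AI]{AI} G.~Anderson and Y.~Ihara, \emph{Pro-$l$ branched
coverings of $\PP^1$ and higher circular $l$-units}, Ann. of Math.
\textbf{128} (1988), 271--293.

\bibitem[AB]{AB} K.~Ardakov and K.~A.~Brown, \emph{Primeness,
semiprimeness and localisation in Iwasawa algebras}, Trans. Amer.
Math. Soc. \textbf{359} (2007), 1499--1515.

\bibitem[Ar]{Ar} V.~I.~Arnold, \emph{The cohomology ring of the
colored braid group}, Mat. Zametki \textbf{5} (1969), 227--231.

\bibitem[Be]{Be} G.~V.~Bely\u{\i}, \emph{On Galois extensions of a
maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43}
(1979), 267--276.

\bibitem[Br]{Br} F.~Brown, \emph{Mixed Tate motives over $\Z$}, Ann.
of Math. \textbf{175} (2012), 949--976.

\bibitem[dJ]{dJ} A.~J.~de~Jong, \emph{Smoothness, semi-stability and
alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

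\bibitem[D]{D1} P.~Deligne, \emph{La conjecture de Weil II}, Publ.
Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[DG]{DG} P.~Deligne and A.~B.~Goncharov, \emph{Groupes
fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup.
\textbf{38} (2005), 1--56.

\bibitem[FR]{FR} M.~Falk and R.~Randell, \emph{The lower central
series of a fiber-type arrangement}, Invent. Math. \textbf{82}
(1985), 77--88.

\bibitem[Ko]{Ko} T.~Kohno, \emph{On the holonomy Lie algebra and the
nilpotent completion of the fundamental group of the complement of
hypersurfaces}, Nagoya Math. J. \textbf{92} (1983), 21--37.

\bibitem[Le]{Le} G.~I.~Lehrer, \emph{The $l$-adic cohomology of
hyperplane complements}, Bull. London Math. Soc. \textbf{24} (1992),
76--82.

\bibitem[LMS]{LMS} N.~Lemire, J.~Min\'a\v{c} and J.~Swallow,
\emph{Galois module structure of Galois cohomology and partial
Euler-Poincar\'e characteristics}, J. Reine Angew. Math. \textbf{613}
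(2007), 147--173.

\bibitem[Ma]{Ma} W.~Magnus, \emph{Beziehungen zwischen Gruppen und
Idealen in einem speziellen Ring}, Math. Ann. \textbf{111} (1935),
259--280.

\bibitem[MPQT]{MPQT} J.~Min\'a\v{c}, F.~W.~Pasini, C.~Quadrelli and
N.~D.~T\^an, \emph{Koszul algebras and quadratic duals in Galois
cohomology}, Adv. Math. \textbf{380} (2021), 107569.

\bibitem[Mo]{Mo} J.~W.~Morgan, \emph{The algebraic topology of smooth
algebraic varieties}, Publ. Math. IH\'ES \textbf{48} (1978),
137--204.

\bibitem[No]{No} M.~V.~Nori, \emph{Constructible sheaves}, in:
Algebra, arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund.
Res., 2002, 471--491.

\bibitem[PV]{PV} L.~Positselski and A.~Vishik, \emph{Koszul duality
and Galois cohomology}, Math. Res. Lett. \textbf{2} (1995), 771--781.

\bibitem[Pr]{Pr} J.~P.~Pridham, \emph{Weight decompositions on
\'etale fundamental groups}, Amer. J. Math. \textbf{131} (2009),
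869--891.

\bibitem[Ps]{Ps} P.~Pstr\k{a}gowski, \emph{The Elementary Type
Conjecture is true}, arXiv:2612.34634.

\bibitem[Q]{Q} D.~Quillen, \emph{The spectrum of an equivariant
cohomology ring I}, Ann. of Math. \textbf{94} (1971), 549--572.

\bibitem[RZ]{RZ} M.~Rapoport and T.~Zink, \emph{\"Uber die lokale
Zetafunktion von Shimuravariet\"aten. Monodromiefiltration und
verschwindende Zyklen in ungleicher Charakteristik}, Invent. Math.
\textbf{68} (1982), 21--101.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et
groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[SGA4]{SGA4} M.~Artin, A.~Grothendieck and J.-L.~Verdier,
\emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas},
Lecture Notes in Math. 269, 270, 305, Springer, 1972--1973.

\bibitem[Sh]{Sh} R.~T.~Sharifi, \emph{Relationships between
conjectures on the structure of pro-$p$ Galois groups unramified
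outside $p$}, Proc. Sympos. Pure Math. \textbf{70} (2002), 275--284.

\end{thebibliography}

\end{document}
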